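# Infinite-time filamentation of vortex patches: Kelvin–Helmholtz roll-up and generic perimeter growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Rayleigh's shear layer of constant vorticity has arbitrarily small analytic periodic perturbations whose boundary length grows at least linearly for all time. More generally, this growth holds for every periodic layer whose energy per unit length exceeds an absolute constant. For bounded patches in the plane, we prove linear perimeter growth on an open dense set of rotationally symmetric patches, and on an open dense set of simply connected patches near the Rankine vortex with no symmetry. Near the disc our criterion is asymptotically sharp, and it applies to star-shaped patches whose boundaries are arbitrarily close to a circle. The proofs combine conservation laws with graph selectors from symplectic topology.

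## 1. Introduction

A vortex patch is a solution $\omega=\mathbf 1_{D_t}$ of the two-dimensional Euler equations
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\psi=(-\psi_y,\psi_x),\qquad \Delta\psi=\omega .$$
If $\partial D_0$ is smooth, the boundary stays regular and $u$ is Lipschitz on bounded time intervals; see [Che, BC], and [AHK] for periodic layers. Write $|\partial D|$ for the length of the boundary. We say that $D_0$ **filaments** if, for some $c>0$,
$$|\partial D_t|\ge c\,(1+|t|)\qquad\text{for all }t\in\mathbb R .$$

Some patches stay coherent forever. Examples are Burbea's rotating patches [Bu], and the quasi-periodic patches constructed near ellipses by Berti, Hassainia and Masmoudi [BHM] and near annuli by Hassainia, Hmidi and Roulley [HHR]. Computations suggest that typical patches filament instead [Dr].

The classical instance is the Kelvin–Helmholtz roll-up of Rayleigh's layer $\{|y|<1\}$ [Ra, PH]. This layer is the flat limit of the annulus $\{b<|x|<1\}$. Its unstable modes are the limits of the hyperbolic modes that [HHR] removes by symmetry: as $b\to1$ with $j(1-b)\to2k$, their discriminant $b^{2j}-(\frac{1-b^2}{2}j-1)^2$ tends to Rayleigh's $e^{-4k}-(2k-1)^2$.

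### Previous results

For patches of one sign, the best results we know are the following.

- Choi and Jeong [CJ] proved perimeter growth on long finite time intervals. Fan, Guo and Luo [FGL] obtained arbitrarily large finite-time growth of the diameter.
- Choi, Jeong and Lim [CJL] proved infinite perimeter growth in a half-cylinder with a rigid wall.
- Drivas, Elgindi and Jeong [DEJ] gave the first smooth patch in $\mathbb R^2$ with linear growth for all time. It has a large hole.
- Brownfield [Br] gave a simply connected example, a disc with three long thin arms. His argument requires rotational symmetry, energy close to that of the disc, and large angular momentum.

These infinite-time examples stay close to a stable steady flow. To our knowledge, no steady patch of one sign was known to have arbitrarily small smooth perturbations with unbounded perimeter, and no genericity theorem for perimeter growth was known.

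### Results

Let $\mathcal C=(\mathbb R/L\mathbb Z)\times\mathbb R$ and $k=2\pi/L$. A **layer** is a region $D\subset\mathcal C$ of area $2L$ bounded by two disjoint, smooth, non-contractible simple closed curves. Its stream function and conserved energy are
$$\psi=G*\mathbf 1_D,\qquad G=\frac1{4\pi}\log(2\cosh ky-2\cos kx),\qquad E=-\frac12\int_D\psi .$$
The flat layer has $E=-\frac23L$.

**Theorem A.** *There are absolute constants $C_0,c_0>0$ such that every layer with $E>C_0L$ filaments. In particular,*
$$D_0=\{|y|<1+\varepsilon\cos kx\}$$
*filaments whenever $0<\varepsilon<1$ and $0<k\le c_0\varepsilon^2$.*

So a fixed steady patch has filamenting perturbations that are arbitrarily small in every $C^n$ norm, and in analytic norms. The hypothesis $E>C_0L$ is an open condition. The theorem also shows that every steady, periodic or quasi-periodic layer has $E\le C_0L$.

Now let $D\subset\mathbb R^2$ be a smooth bounded connected domain of area $\pi$, with barycenter $b$. Let $B$ be the unit disc. The following quantities are nonnegative and conserved:
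$$\mathcal E=\frac1{2\pi}\Big(\iint_{D\times D}-\iint_{B\times B}\Big)\log|x-x'|,\qquad \mathcal J=\int_D|x-b|^2-\frac\pi2 .$$
So is the area $A\ge\pi$ enclosed by the outer boundary. We call $D$ *$m$-fold symmetric* if it is invariant under rotation by $2\pi/m$ about the origin, so $m=1$ imposes nothing. Put $\Omega_m=\frac{m-1}{2m}$ for $m\ge2$, and $\Omega_1=\frac14$.

**Theorem B.** *For every $m\ge1$ and $\eta>0$ there is $\delta>0$ such that every simply connected $m$-fold symmetric patch with*
$$\mathcal E<\delta\qquad\text{and}\qquad \mathcal E<(\Omega_m-\eta)\,\mathcal J$$
*filaments. This is false with $\Omega_m+\eta$ in place of $\Omega_m-\eta$.*

**Theorem C.** *There is an absolute constant $K$ such that every connected $m$-fold symmetric patch, $m\ge2$, with $\mathcal J>KA^2e^{K\mathcal E}$ filaments.*

Equip these patches with the distance
$$d(D,D')=\int_{D\triangle D'}(1+|x|)\,dx+|A(D)-A(D')| .$$

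**Corollary D.**

1. *There are filamenting patches with analytic star-shaped boundary arbitrarily close to the unit circle in Hausdorff distance.*
2. *There is $\delta_0>0$ such that, among all simply connected patches with $\mathcal E<\delta_0$, the filamenting ones contain an open dense set.*
3. *For each $m\ge2$, among all connected $m$-fold symmetric patches with a given number of holes, the filamenting ones contain an open dense set.*

The perturbations in part 1 are arbitrarily small in the weighted $L^1$ norm in which the disc is Lyapunov stable [SV]. By part 3, each KAM solution of [HHR] is a limit of doubly connected filamenting patches with the same symmetry.

Two limitations should be noted. In Theorem A the period grows as the amplitude shrinks; for short periods the flat layer is nonlinearly stable [BD]. The bounded patches in Corollary D are not $C^1$-small perturbations, and we do not settle whether such perturbations of the disc can filament.

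### Method

The motion of a given particle is out of reach for large times. We use a symplectic minimax principle to produce, for each $T$, *one* particle with large action or large winding on $[0,T]$.

For Theorem A, Kelvin's circulation theorem converts the action of that particle into boundary length. No stability is needed. The computation is related to the virial identities for interfaces in [AZ].

For Theorems B and C we use two ideas of Brownfield [Br]: angular momentum forces the patch to have an outer tip at all times, and a ray from that tip blocks the exterior fluid. The minimax principle replaces the twisting theorem of [DEJ], which we do not use. Polterovich [Po] used symplectic rigidity to find orbits with large rotation in another setting.

Reflection in a line reverses time and preserves our hypotheses. Perimeters are bounded below. It therefore suffices to prove $|\partial D_T|\ge cT-C$ for large $T>0$.

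## 2. Exceptional trajectories

Given $f(t,q,p)$ on $[t_0,t_1]\times\mathbb R^2$, consider
$$\dot q=-f_p,\qquad \dot p=f_q .$$
Call a trajectory *admissible* if $p(t_0)=0$. Its *action* is $\int(p\dot q+f)\,dt$.

We use the existence of variational solutions of Hamilton–Jacobi equations, due to Sikorav, Chaperon and Viterbo [Cha, Vi]; see [Be, §2.2] and [Ro]. We state it for the Hamiltonian $-f$ and zero initial data.

**Theorem 2.1.** *Let $f$ be smooth and bounded together with all its derivatives. There is a locally Lipschitz function $S(t,q)$, with $S(t_0,\cdot)=0$, such that each value $S(t,q)$ is the action on $[t_0,t]$ of an admissible trajectory ending above $q$.*

**Lemma 2.2.** *Suppose that, on every strip $\{|p|\le p_0\}$, the function $f$ is piecewise continuous in $t$ with values in $C^1_b$, and $\nabla f$ is Lipschitz uniformly in $t$. Suppose that all admissible trajectories stay in one such strip. Let $q_1<q_2$.*

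*(a) Some admissible trajectory has action at least*
$$\frac1{q_2-q_1}\int_{t_0}^{t_1}\!\!\int_{q_1}^{q_2}\inf_pf(t,q,p)\,dq\,dt .$$

*(b) Some admissible trajectory has $q(t_1)\in[q_1,q_2]$ and*
$$p(t_1)\ge\frac1{q_2-q_1}\int_{t_0}^{t_1}\Big(\inf_pf(t,q_2,p)-\sup_pf(t,q_1,p)\Big)dt .$$

*Proof.* Choose $p_0$ so that admissible trajectories satisfy $|p|\le p_0-1$. We prove the stronger statements in which the extrema are taken over $|p|\le p_0$.

By cutting off and mollifying, approximate $f$ in $L^1_tC^1_b(\{|p|\le p_0\})$ by functions as in Theorem 2.1. By Gronwall's inequality, admissible trajectories and their actions converge uniformly. The trajectories found below end over $[q_1,q_2]$, so they have convergent subsequences. We may therefore assume that Theorem 2.1 applies.

The map $(t,q(t_0))\mapsto(t,q(t))$ defined by admissible trajectories is proper. By Sard's theorem, almost every point is a regular value. Near a regular value there are finitely many smooth families of admissible trajectories. Their actions satisfy $dS_i=p\,dq+f\,dt$, where $p$ is the final momentum. Also $dS=dS_i$ almost everywhere on $\{S=S_i\}$.

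Hence, for almost every $(t,q)$, the point $(q,S_q)$ is the time-$t$ position of an admissible trajectory, and $S_t=f(t,q,S_q)$. Integrating and using continuity, we get for all $(t,q)$
$$\int_{t_0}^t\min_{|p|\le p_0}f(s,q,p)\,ds\le S(t,q)\le\int_{t_0}^t\max_{|p|\le p_0}f(s,q,p)\,ds .$$

For (a), take a maximum point of $S(t_1,\cdot)$ on $[q_1,q_2]$.

For (b), use $S(t,q_2)-S(t,q_1)=\int_{q_1}^{q_2}S_q\,dq$. For almost every $t$, it gives an admissible trajectory with $q(t)\in[q_1,q_2]$ and $(q_2-q_1)p(t)\ge S(t,q_2)-S(t,q_1)$. Let $t\to t_1$ and pass to a subsequence. ∎

We also use two standard consequences of Moser's argument.

- A smooth non-contractible simple closed curve in $\mathcal C$ with $\oint y\,dx=0$ is the image of $\{y=0\}$ under a compactly supported Hamiltonian isotopy.
- A smooth Jordan domain containing $0$ is the image of the centered disc of the same area under a smooth Hamiltonian isotopy that fixes $0$ and has bounded Lipschitz velocity.

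## 3. Proof of Theorem A

Let $\Gamma^+_t$ and $\Gamma^-_t$ be the upper and lower boundaries, oriented in the direction of increasing $x$. Put $\ell(t)=|\partial D_t|\ge2L$. In this section $C$ may depend on $L$ and $D_0$, but not on time.

Translate vertically so that $\oint_{\Gamma^+}y\,dx=0$, and hence $\oint_{\Gamma^-}y\,dx=-2L$. These integrals are conserved because the flow is Hamiltonian. So $\Gamma_t^+$ meets $\{y=0\}$, $\Gamma_t^-$ meets $\{y=-2\}$, and $D_t\subset\{|y|\le\ell+2\}$.

### 3.1 Preliminaries

We have
$$G=\frac{|y|}{2L}-\frac1{2\pi}\sum_{n\ge1}\frac{e^{-nk|y|}\cos nkx}{n}.\tag{1}$$
The velocity satisfies $|u|\le C$. At height $s$ above the highest point of $D_t$ we have $|u-(-1,0)|\le Ce^{-ks}$. The same holds below the lowest point, with $(1,0)$. As $|y|\to\infty$, we have $\psi=|y-\bar y|+o(1)$, where $\bar y$ is the mean height of $D_t$.

Since $\nabla G$ is odd and $yG_y\ge0$,
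$$\int_Du=0,\qquad \int_Dy\,\psi_y=\frac12\iint_{D\times D}(y-y')\,G_y(z-z')\,dz\,dz'\ge0.\tag{2}$$
In particular $\bar y$ is conserved. Integration by parts gives
$$2E=\int_{\mathcal C}(|u|^2-1).\tag{3}$$
The function $G-|y|/2L$ is integrable, so conservation of energy bounds $\iint_{D\times D}|y-y'|$. Therefore
$$\int_{D_t}|y|\le C.\tag{4}$$

### 3.2 An inequality at fixed time

Set $\psi_*(x)=\min_y\psi(x,y)$.

**Lemma 3.1.** *There is an absolute constant $C_0$ such that every layer satisfies*
$$2\int_0^L\psi_*\,dx+E-2\int_D|u|^2\ge-C_0L .$$

*Proof.* For large $N$,
$$\int_{-N}^N|u|\,dy\ge\psi(x,N)+\psi(x,-N)-2\psi_*(x).$$
Letting $N\to\infty$ gives $2\psi_*(x)\ge\int_{\mathbb R}(1-|u|)\,dy$. By (3),
$$2\int_0^L\psi_*\,dx+E\ge\frac12\int_{\mathcal C}(|u|-1)^2 .$$
With $V=(|u|-1)_+$, it remains to show
$$2\int_D|u|^2\le\frac12\int_{\mathcal C}V^2+C_0L.\tag{5}$$

Extend everything periodically to $\mathbb R^2$, and let $M$ be the centered Hardy–Littlewood maximal operator. Then
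$$\int_{\mathcal C}(MV)^2\le C_1\int_{\mathcal C}V^2$$
with $C_1$ absolute. To see this, apply the planar maximal inequality to the restriction of $V$ to $N$ periods, divide by $N$, and let $N\to\infty$.

Fix $\lambda\ge2$, and let $r(z)$ be the distance from $z$ to the closed set $\{M|u|\le\lambda\}$. The function $r$ is periodic and $1$-Lipschitz. It vanishes for large $|y|$, because $M|u|\le1+MV$. We claim that
$$|u(z)|\le4\lambda+6\sqrt{\lambda r(z)}.\tag{6}$$

This is clear if $r=r(z)=0$. Otherwise choose $z'$ with $|z-z'|=r$ and $M|u|(z')\le\lambda$. The average of $|u|$ over $B(z,r)$ is then at most $4\lambda$. Testing $\Delta\psi=\mathbf 1_D$ against a cutoff function gives
$$\mu:=|D\cap B(z,r)|\le\frac1r\int_{B(z,2r)}|u|\le9\pi\lambda r .$$
The planar Biot–Savart field of $D\cap B(z,r)$ is bounded by $\sqrt{\mu/\pi}$, and $u$ minus this field is harmonic in $B(z,r)$. The mean value property gives $|u(z)|\le4\lambda+2\sqrt{\mu/\pi}$. This proves (6).

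Next,
$$\int_Dr=-\int_{\mathcal C}\nabla r\cdot\nabla\psi\le\int_{\{M|u|>\lambda\}}|u| .$$
Squaring (6) and integrating over $D$ therefore yields
$$\int_D|u|^2\le64\lambda^2L+72\lambda\int_{\{M|u|>\lambda\}}|u| .$$
Integrate against $d\lambda/\lambda$ over $[2,\Lambda]$, and use
$$|u|\,(M|u|-2)_+\le(1+MV)(MV-1)_+\le(MV)^2 .$$
We obtain
$$\log(\Lambda/2)\int_D|u|^2\le32\Lambda^2L+72C_1\int_{\mathcal C}V^2 .$$
The choice $\log(\Lambda/2)=288C_1$ gives (5). ∎

### 3.3 A functional controlled by length

Consider the one-forms
$$\beta=(u_1+1)\,dx+u_2\,dy,\qquad\alpha=\beta+y\,dx .$$
Above $\Gamma_t^+$, the form $\beta$ is closed and decays exponentially. So $\beta=d\phi$ there, with $\phi\to0$ as $y\to+\infty$.

In $D_t$ we have $d\alpha=(\omega-1)\,dx\wedge dy=0$. Also $\oint_{\Gamma^+}\alpha=0$. So $\alpha=d\Theta$ on $\overline{D_t}$.

For a fluid particle $z(t)=(x(t),y(t))\in\Gamma_t^+$, define
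$$F(t)=\int_{D_t}\big(\Theta(t,z(t))-\Theta(t,w)\big)\,dw-2L\,\phi(t,z(t)).$$

**Lemma 3.2.** *We have*
$$F'(t)\ge2L\,(\psi+yu_1)(t,z(t))+2E-2\int_{D_t}|u|^2 .$$

*Proof.* The Euler equation reads $\partial_tu+\omega u^\perp+\nabla Q=0$, where $Q=P+\frac12|u|^2$ and $P$ is the pressure. Taking the divergence gives
$$Q(z)=\int_D\nabla^\perp G(z-w)\cdot u(w)\,dw .$$
By (2), $Q\to0$ as $|y|\to\infty$. Since the kernel is odd, $\int_DQ=-\int_D|u|^2$.

Put $g=|u|^2-Q+u_1$. Then $g\to0$ as $y\to+\infty$, and $\int_Dg=2\int_D|u|^2$.

For an arc $\gamma_t$ transported by the flow, Kelvin's computation gives
$$\frac d{dt}\int_{\gamma_t}\beta=\big[\tfrac12|u|^2-P+u_1\big]=[g],$$
$$\frac d{dt}\int_{\gamma_t}y\,dx=[yu_1]+\int_{\gamma_t}(u_2\,dx-u_1\,dy)=[yu_1+\psi].$$
Brackets denote the difference between the two endpoints.

Sending one endpoint to $y=+\infty$ in the first formula shows that $\frac d{dt}\phi(t,z(t))=g(t,z(t))$. Now apply both formulas to arcs in $\overline{D_t}$ from a particle $w(t)$ to $z(t)$, and integrate over $w(0)\in D_0$. This gives
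$$F'=2L(\psi+yu_1)(z)-\int_D(g+\psi+yu_1).$$
The last integral equals $2\int_D|u|^2-2E-\int_Dy\psi_y$. The lemma follows from (2). ∎

**Lemma 3.3.** $|F(t)|\le C(1+|y(t)|)\,\ell(t)$.

*Proof.* Follow $\Gamma^+$ from $z$ to its highest point, and then go vertically upward. Integrating $\beta$ along this path gives $|\phi(z)|\le C\ell$.

Any $w\in D$ can be joined to $z$ in $\overline D$ by a path of length at most $C\ell$. Indeed, move vertically to $\partial D$ and then along the boundary. If necessary, pass vertically from the highest point of $\Gamma^-$ to $\Gamma^+$. Let $\gamma$ be a shortest path from $w$ to $z$ in $\overline D$. It is simple, and $|\int_\gamma\beta|\le C\ell$.

Let $H$ be the larger of the absolute heights of $w$ and $z$. We claim that
$$\Big|\int_\gamma y\,dx\Big|\le(H+L)\,|\gamma| .$$
The truncation of $y$ to $[-H,H]$ contributes at most $H|\gamma|$. Each excursion $\gamma'$ of $\gamma$ above height $H$ is a simple arc that cuts a bounded disc off the half-cylinder $\{y>H\}$. By Stokes' theorem, $|\int_{\gamma'}(y-H)\,dx|$ is the area of that disc. This area is at most $L|\gamma'|$. Excursions below $-H$ are treated in the same way, and the claim follows.

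Hence $|\Theta(z)-\Theta(w)|\le C(1+H)\ell$. Integrate in $w$ and use (4). ∎

### 3.4 Conclusion

Fix $T>0$. Apply Lemma 2.2(a), with $(q,p)=(x,y)$ and $[q_1,q_2]=[0,L]$, to the following function $f$.

- On $[-1,0]$, a fixed stream function whose flow carries $\{y=0\}$ to $\Gamma_0^+$.
- On $[0,T]$, the function $\psi$.
- On $[T,T+1]$, the function $Ny^2/2$.

In the last stage $\inf f=0$, the height is constant, and the action is $-Ny(T)^2/2$. We obtain a particle $z(t)\in\Gamma_t^+$ with
$$\int_0^T(\psi+yu_1)(t,z(t))\,dt-\frac N2y(T)^2\ge\frac1L\int_0^T\!\!\int_0^L\psi_*\,dx\,dt-C,$$
where $C$ is independent of $N$ and $T$.

For fixed $T$, both integrals are bounded independently of $N$. So we may take $N$ large enough to force $|y(T)|\le1$. Lemmas 3.3, 3.2 and 3.1 now give
$$C\ell(T)+C\ \ge\ F(T)-F(0)\ \ge\ \int_0^T\Big(2\int_0^L\psi_*\,dx+2E-2\int_{D_t}|u|^2\Big)dt-C\ \ge\ (E-C_0L)\,T-C .$$
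This proves the first assertion.

Finally let $D_0=\{|y|<1+\varepsilon\cos kx\}$. Each kernel $e^{-nk|y|}\cos nkx$ in (1) is positive semidefinite, so we may discard the terms $n\ge2$ in a lower bound for $E$. We have $|y-y'|\le4$ on $D_0\times D_0$, and $\int_{D_0}e^{ikx}=\varepsilon L$. Therefore
$$E\ge-4L+\frac1{4\pi}\big(\varepsilon^2L^2-4k(2L)^2\big)=\Big(\frac{\varepsilon^2}{2k}-12\Big)L .$$
So $c_0=1/(2C_0+26)$ works. ∎

## 4. A twisting inequality

From now on $x$ denotes a point of $\mathbb R^2$.

Let $v=\nabla^\perp H$ be a bounded continuous vector field on $[0,T]\times\mathbb R^2$, uniformly Lipschitz in space, with $v(t,0)=0$. Let $\Gamma_0$ be a smooth Jordan curve around $0$ enclosing area $A$, and let $\Gamma_t$ be its image under the flow. Fix radii $r_1<r_2$ with $\pi\le A<\pi r_1^2$, and set
$$\kappa(t)=\frac2{r_2^2-r_1^2}\Big(\min_{|x|=r_2}H-\max_{|x|=r_1}H\Big).$$

Let $0=t_0<\dots<t_n=T$ and $R_i=\max_{\Gamma_{t_i}}|x|$. Note that $R_i\ge1$. Suppose that every particle with $|x(t_i)|\ge R_i$ gains polar angle at most $W_i$ during $[t_i,t_{i+1}]$.

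**Proposition 4.1.** *Under these assumptions,*
$$\pi|\Gamma_T|\ge\int_0^T\kappa\,dt-\sum_{i<n}(W_i+2\pi)-C .$$
*The constant $C$ depends only on $r_1,r_2,\Gamma_0$, and is locally uniform in $\Gamma_0$ for the $C^1$ topology.*

*Proof.* **Step 1: a fast exterior particle.** Put $\tau=|x|^2/2$ and $\tau_i=r_i^2/2$ for $i=1,2$. Choose $\tau_0$ with $A/2\pi<\tau_0<\tau_1$. Precede the given flow by two stages.

- On $[-2,-1]$, use the stream function $-N\zeta(\tau)$. Here $\zeta$ is smooth and nondecreasing, with $\zeta'=1$ on $[0,\tau_0]$ and $\zeta'=0$ on $[\tau_1,\infty)$.
- On $[-1,0]$, use a fixed Hamiltonian isotopy fixing $0$, after which the image of $\{\tau<\tau_0\}$ contains $\Gamma_0$ and its interior. The same isotopy works for all nearby curves.

The first stage contributes nothing to $\int\kappa$ and never increases an angle. The second changes $\int\kappa$ and all angles by at most $C$.

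In the coordinates $q=\tau$, $p=\theta\in\mathbb R$, the flow has the form considered in Section 2, with $f$ the stream function. Multiply $f$ by a cutoff in $\tau$ that is compactly supported in $(0,\infty)$. Choose it equal to $1$ near all trajectories that end in $\{\tau_1\le\tau\le\tau_2\}$. Lemma 2.2(b) then gives a trajectory of the uncut flow that ends in this annulus and gains total angle at least $\int_0^T\kappa-C$.

A trajectory starting in $\{\tau\le\tau_0\}$ gains at most $-N+C+T\|\nabla v\|_\infty$. For large $N$, our trajectory cannot be one of these. We obtain a particle $z(t)$ outside $\Gamma_t$ with
$$|z(T)|\ge r_1,\qquad\theta(z(T))-\theta(z(0))\ge\int_0^T\kappa\,dt-C.\tag{7}$$

**Step 2: blocking** (compare [Br]). Work in the universal cover $\{(\theta,r):r>0\}$ of the punctured plane. The curve $\Gamma_t$ lifts to a simple periodic curve $\widetilde\Gamma_t$, with the exterior above it.

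Call a *spoke* a simple curve that starts on $\widetilde\Gamma_t$, otherwise lies in the exterior, and has $r\to\infty$ with $\theta$ bounded. A spoke divides $\widetilde\Gamma_t$ into a left and a right half, and divides the exterior into a left and a right part. The flow preserves spokes and their sides.

At each time $t_i$, choose a point of $\Gamma_{t_i}$ farthest from $0$, the *tip*. The vertical half-lines above its lifts are spokes spaced $2\pi$ apart. We choose one of them, $\sigma_i\subset\{\theta=\theta_i\}$, so that $z(t_i)$ lies to its left.

Let $\nu$ be the total variation of $\theta$ along $\Gamma_0$. Choose $\theta_0$ with $\theta_0-\theta(z(0))\in(\nu,\nu+2\pi]$. The right half of $\widetilde\Gamma_0$ lies in $\{\theta\ge\theta_0-\nu\}$. Moving vertically down from $z(0)$, we therefore hit the left half. So $z(0)$ is to the left of $\sigma_0$.

Given $\sigma_i$, its image at time $t_{i+1}$ lies in $\{\theta\le\theta_i+W_i\}$. Choose $\theta_{i+1}\in(\theta_i+W_i,\theta_i+W_i+2\pi]$. The image of $\sigma_i$ is disjoint from $\sigma_{i+1}$ and lies to its left. Hence so does $z(t_{i+1})$. By induction,
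$$\theta_n\le\theta(z(0))+\sum_{i<n}(W_i+2\pi)+C.\tag{8}$$

**Step 3: length.** Let $\Lambda=\theta(z(T))-\theta_n$. By (7) and (8), it suffices to prove $\Lambda\le\pi|\Gamma_T|$. Assume $\Lambda>0$.

The upward vertical ray from $z(T)$ misses $\sigma_n$. It starts to the left of $\sigma_n$ and ends to the right. So it meets $\widetilde\Gamma_T$, and its first intersection lies on the left half. Follow $\widetilde\Gamma_T$ from there to the next lift of the tip, whose angle is at most $\theta_n$. This projects to a simple arc of $\Gamma_T$ along which $\theta$ decreases by at least $\Lambda$. Both endpoints have modulus at least $1$.

For any such arc, the net change of angle is at most $\pi$ times the length. Outside the unit disc this follows from $|d\theta|\le ds$. Consider an excursion inside the disc, with net change of angle $\Delta$. Its lift is disjoint from its own translate by $2\pi$, so their endpoints cannot interlace. Thus $|\Delta|\le2\pi$.

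If $|\Delta|\le\pi$, the excursion has length at least $2\sin(|\Delta|/2)$. If $|\Delta|>\pi$, it meets the ray opposite to its starting point and has length at least $2$. In both cases the length is at least $|\Delta|/\pi$. ∎

## 5. Proof of Theorem C

In the plane, $\psi(x)=\frac1{2\pi}\int_D\log|x-x'|\,dx'$. Rearrangement gives $\int_D|x-x'|^{-1}dx'\le2\pi$, so $|u|\le1$. All constants in this section are absolute.

By symmetry, $u(t,0)=0$ and $b=0$. The outer boundary $\Gamma_t$ surrounds $0$. Indeed, the rotation has a fixed point in the closed region bounded by $\Gamma_t$, and it cannot fix a point of $\Gamma_t$ together with its normal.

Since $\log(1+s)\le\log s+1/s$, at all times
$$\iint_{D_t\times D_t}\log(1+|x-x'|)\le C(1+\mathcal E).$$
Some rotation $\mathsf R$ in the symmetry group satisfies $|x-\mathsf Rx|\ge|x|$ for all $x$. Hence
$$\log(1+|x|)\le\log(1+|x-x'|)+\log(1+|\mathsf Rx-x'|).$$
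Integrating over $D_t\times D_t$ gives $\int_{D_t}\log(1+|x|)\le C(1+\mathcal E)$. Moreover,
$$\big|\log|x-x'|-\log(1+|x|)\big|\le\log(1+|x'|)+|x-x'|^{-1}.$$
It follows that
$$\big|\psi(t,x)-\tfrac12\log(1+|x|)\big|\le C(1+\mathcal E).$$
Take $r_1=\sqrt A$ and $r_2=r_1e^{C_2(1+\mathcal E)}$, with $C_2$ large. Then $\kappa(t)\ge2/r_2^2$ for all $t$.

Conservation of $\mathcal J$ gives $\max_{\Gamma_t}|x|\ge R:=\sqrt{\mathcal J/\pi}$. Divide $[0,T]$ into at most $2T/R+1$ intervals of length at most $R/2$. On each of them, a particle starting at radius at least $R$ stays at radius at least $R/2$. So we may take $W_i=1$. Proposition 4.1 gives
$$\pi|\Gamma_T|\ge\Big(\frac2{r_2^2}-\frac{16}R\Big)T-C(D_0).$$
The slope is positive when $\mathcal J>64\pi A^2e^{4C_2(1+\mathcal E)}$. ∎

## 6. Proof of Theorem B

### 6.1 The conserved quantities force a tip

The following is a second-variation estimate of the kind used by Wan [Wa].

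**Lemma 6.1.** *Let $D$ be $m$-fold symmetric, with area $\pi$ and barycenter $0$. If $D\subset B(0,1+h)$ with $h\le1$, then*
$$\mathcal E\ge(\Omega_m-C\sqrt h)\,\mathcal J .$$

*Proof.* Let $f=\mathbf 1_D-\mathbf 1_B$, let $\varphi=\frac1{2\pi}\log|\cdot|*f$, and let $X=\|\nabla\varphi\|_{L^2}$. The stream function $\psi_B$ of the disc is $\frac14(|x|^2-1)$ inside $B$ and $\frac12\log|x|$ outside. We have
$$\mathcal J=\int\big||x|^2-1\big|\,|f|,\qquad \mathcal E=2\int f\psi_B-X^2.\tag{9}$$
Hence $2\int f\psi_B\ge(\frac12-Ch)\mathcal J$. Also $\|f\|_{L^1}\le Ch$, so $\|\nabla\varphi\|_\infty\le C\sqrt h$.

Put $\varrho(\theta)=\int_0^\infty f(re^{i\theta})\,r\,dr$. On each ray, the integral of $|r^2-1|\,|f|\,r$ with $\varrho$ prescribed is least when $f$ is supported on an interval adjacent to $r=1$. This gives $\int\varrho^2d\theta\le\mathcal J$. Replacing $\varphi(re^{i\theta})$ by $\varphi(e^{i\theta})$, we find
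$$X^2=-\int f\varphi\le-\int_0^{2\pi}\varrho(\theta)\,\varphi(e^{i\theta})\,d\theta+C\sqrt h\,\mathcal J .$$

Let $m'=\max(m,2)$. The Fourier modes of $\varrho$ of order less than $m'$ vanish, except for the modes $\pm1$ when $m=1$. In that case $\int fx\,dx=0$, so
$$\Big|\int\varrho\, e^{i\theta}d\theta\Big|=\Big|\int f\,\Big(\frac x{|x|}-x\Big)dx\Big|\le\mathcal J .$$
These two modes therefore contribute at most $C\sqrt h\,\mathcal J$.

By Dirichlet's principle inside and outside $B$, the modes of $\varphi(e^{i\theta})$ of order at least $m'$ have $L^2(d\theta)$ norm at most $X/\sqrt{2m'}$. Thus
$$X^2\le X\sqrt{\mathcal J/2m'}+C\sqrt h\,\mathcal J .$$
This gives $X^2\le(\frac1{2m'}+C\sqrt h)\mathcal J$. Since $\Omega_m=\frac12-\frac1{2m'}$, the lemma follows from (9). ∎

Fix $h\le1$ with $C\sqrt h\le\eta$. Under the hypotheses of Theorem B,
$$D_t\not\subset B(b,1+h)\quad\text{for all }t.\tag{10}$$
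Until the end of §6.3, constants may depend on $h$, but not on $\delta$ or $T$.

### 6.2 A slowly moving center

We use the stability inequality
$$\inf_{a\in\mathbb R^2}|D\triangle B(a,1)|^2\le C\mathcal E .$$
It follows from Frank and Lieb [FL], as noted by Yan and Yao [YY]; see [Br, Proposition 1.1].

Let $\Upsilon:\mathbb R\to\mathbb R$ be smooth and bounded, with bounded positive derivative and $\Upsilon(s)=s$ for $|s|\le2$. Define a $C^1$ path $c(t)$ by
$$\int_{D_t}\Upsilon(x_i-c_i(t))\,dx=0,\qquad i=1,2 .$$
By the stability inequality and monotonicity, $c(t)$ is within $C\sqrt\delta$ of the center of an optimal disc. So, with $\epsilon=C\sqrt\delta$ and $u_B=\nabla^\perp\psi_B$,
$$|D_t\triangle B(c(t),1)|\le\epsilon,\qquad\|u-u_B(\cdot-c)\|_\infty\le\sqrt\epsilon,\qquad|\dot c|\le C\epsilon.\tag{11}$$
For the last bound, differentiate the definition of $c$ and use $\int_Du=0$:
$$\dot c_i\int_D\Upsilon'=\int_D(\Upsilon'-1)\,u_i=O(\epsilon).$$

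Put $R=1+h/2$. If $D_t\subset B(c(t),R)$, then $|b-c(t)|\le C\epsilon$. For small $\delta$ this contradicts (10). Hence
$$D_t\not\subset B(c(t),R)\quad\text{for all }t.\tag{12}$$

### 6.3 Following a particle of the patch

Proposition 4.1 requires a fixed point inside the curve, and without symmetry there need not be one. We create one by following a particle that is usually in the core.

Fix radii $1<\rho_1<\rho_2<r_1<r_2<R'<R$. Let $\Pi:\mathbb R^2\to B(0,\rho_2)$ be smooth, with bounded derivative, and equal to the identity on $B(0,\rho_1)$.

For $|\xi|\le\rho_2$, take a smooth divergence-free field that depends linearly on $\xi$, is supported in $B(0,r_1)$, and equals $\xi$ on $B(0,\rho_2)$. Let $\Xi_\xi$ be its time-one map. Then $\Xi_\xi(0)=\xi$.

For a fluid particle $a(t)\in D_t$, define area-preserving maps
$$\chi_t(x)=a(t)-\xi(t)+\Xi_{\xi(t)}(x),\qquad\xi(t)=\Pi(a(t)-c(t)).$$
They are uniformly bi-Lipschitz, and $\chi_t(0)=a(t)$.

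Let $\Phi_t$ be the Euler flow. The flow $\chi_t^{-1}\circ\Phi_t\circ\chi_0$ fixes $0$ and transports the curve $\Gamma_t=\chi_t^{-1}(\partial D_t)$, which surrounds $0$ and encloses area $\pi$. Its velocity $v$ satisfies $|v|\le C$.

Whenever $|a-c|<\rho_1$, the map $\chi_t$ is translation by $c(t)$ outside $B(0,r_1)$. At such times, (11) and (12) give
$$v(t,x)=\frac{x^\perp}{2|x|^2}+O(\sqrt\epsilon)\quad\text{for }|x|\ge r_1,\qquad\max_{\Gamma_t}|x|\ge R.\tag{13}$$

Set
$$\gamma=\frac1{2r_2^2}-\frac1{2R'^2}>0,\qquad T_0=\frac{8\pi}\gamma .$$
For $T\ge T_0$, divide $[0,T]$ into $n$ equal intervals with length in $[T_0,2T_0]$. Call an interval *good* if $|a-c|<1$ at its initial time, and *bad* otherwise.

Fix a compact set $K_0\subset D_0$ of area at least $1$. By (11), each interval is bad for a set of initial points $a(0)$ of area at most $\epsilon$. So we can choose $a(0)\in K_0$ with at most $\epsilon n$ bad intervals. We estimate the contribution of each interval to $\int\kappa-\sum(W_i+2\pi)$.

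*Good intervals.* Let $I$ be good. By (11), $|a-c|$ changes at rate $O(\sqrt\epsilon)$. So (13) holds throughout $I$ if $\delta$ is small. It implies
$$\kappa\ge\frac1{2r_2^2}-C\sqrt\epsilon .$$
It also shows that particles starting at radius at least $R$ stay at radius at least $R'$ during $I$. We may therefore take $W_i=(\frac1{2R'^2}+C\sqrt\epsilon)|I|$. The contribution of $I$ is at least
$$(\gamma-C\sqrt\epsilon)|I|-2\pi\ge2\pi .$$

*Bad intervals.* Subdivide a bad interval into at most $C$ pieces of length at most $1/(2\|v\|_\infty)$. Since $R_i\ge1$, we may take $W_i=1$ on each piece. Also $\kappa\ge-C$. The contribution is at least $-C$.

For small $\delta$, the total is at least $2\pi(1-\epsilon)n-C\epsilon n\ge n$. By compactness, the constant in Proposition 4.1 is uniform over $a(0)\in K_0$. Therefore
$$C|\partial D_T|\ge\pi|\Gamma_T|\ge\frac T{2T_0}-C(D_0).$$
This proves that $D_0$ filaments.

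### 6.4 Sharpness

For $m\ge2$, Burbea's rotating patches [Bu], normalized to area $\pi$, have the form
$$\{|x|^2<1+s\cos m\theta+o(s)\},\qquad s\to0 .$$
Their perimeter is constant in time. They satisfy $\mathcal J\sim\pi s^2/4$ and $2\int f\psi_B\le\mathcal J/2$.

Test $f$ against $\zeta=\min(r,1/r)^m\cos m\theta$. We have $\int f\zeta\sim\pi s/2$ and $\|\nabla\zeta\|_{L^2}^2=2\pi m$. So $X^2\ge(\frac1{2m}-o(1))\mathcal J$. By (9),
$$\mathcal E\le(\Omega_m+o(1))\mathcal J\to0 .$$
For $m=1$, use the branch $m=2$. This completes the proof of Theorem B. ∎

## 7. Proof of Corollary D

**Part 1.** Let $m\ge7$ and $D=\{|x|^2<1+g(\theta)\}$, where $g$ is $2\pi/m$-periodic, has mean zero, and satisfies $-1<g\le1$. Use (9) and the inequality $\log(1+s)\le s-s^2/4$ on $[0,1]$. They give
$$\mathcal J=\frac14\int g^2\,d\theta,\qquad\mathcal E\le\frac14\int g^2\Big(\frac12-\frac{g_+}{12}\Big)d\theta .$$

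Let $g=7/m$ on $m$ equally spaced arcs of total length $w$. Elsewhere let $g$ be the constant, of size $O(w)$, that makes the mean zero. As $w\to0$,
$$\mathcal E\to0,\qquad\limsup\frac{\mathcal E}{\mathcal J}\le\frac12-\frac7{12m}=\Omega_m-\frac1{12m}.$$
So the strict inequalities of Theorem B hold, with $\eta=1/(24m)$, for small $w$. They persist when $g$ is smoothed by a sufficiently concentrated Poisson kernel. The resulting boundary is analytic, star-shaped, and within $4/m$ of the unit circle. Let $m\to\infty$.

**Parts 2 and 3.** For the distance $d$, the quantities $\mathcal E$, $A$ and $b$ are continuous, and $\mathcal J$ is lower semicontinuous. So the hypotheses of Theorems B and C define open sets. For part 2, let $\delta_0$ be the constant of Theorem B for $m=1$ and $\eta=\frac18$.

To prove density, attach $m$ symmetrically placed smooth radial fingers at outermost points of the given patch. Give them length $R$ and width comparable to $R^{-5/2}$, and rescale to area $\pi$. This preserves the symmetry and the number of holes.

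As $R\to\infty$, the new patch converges to the old one for $d$, since the fingers contribute $O(R^{-1/2})$. Meanwhile $\mathcal J\ge cR^{1/2}\to\infty$. Hence the relevant hypothesis holds for large $R$. ∎
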